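\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\Otil}{\tilde O}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ld}{\operatorname{load}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R_{\ge0}}
\newcommand{\Fin}{F^{\mathrm{int}}}
\newcommand{\Fex}{F^{\mathrm{ext}}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Multi-Commodity Flow at the Thorup--Zwick Trade-off}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
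For every integer $r\ge1$ and constant $\delta>0$, we approximate the value of concurrent and non-concurrent $k$-commodity flow in undirected graphs within a factor $2r-1+\delta$ in $\Otil(m^{1+o(1)}n^{1/r}+k)$ time. Edge capacities, vertex capacities and a cost budget are all allowed. In particular, $O((m+k)^{1+\epsilon})$ time suffices for a factor $2/\epsilon+2$, where the previous bound was $2^{\poly(1/\epsilon)}$.

The algorithm is a randomized reduction to $\Otil(n^{1/r})$ single-commodity minimum-cost flows. It defines a large recursion tree whose branches average to a good flow, and it executes only a few random branches. Under the Erd\H{o}s girth conjecture, the trade-off is optimal among algorithms that bound the flow value by merging commodities. The linear dependence on $1/\epsilon$ is optimal for such algorithms unconditionally.
\end{abstract}

\section{Introduction}

In a multi-commodity flow problem, $k$ terminal pairs compete for the capacity of a graph with $n$ vertices and $m$ edges. One may ask for the largest routable multiple of a given demand (\emph{concurrent flow}) or for the largest total amount sent between the pairs (\emph{non-concurrent flow}). Both problems are linear programs. A long line of work gives $(1+\delta)$-approximations in $km^{1+o(1)}$ time \cite{Rad97,GK96,She17,CGS25,HJLSW25,Kol26} or in $\Otil((m+k)n)$ time \cite{Mad10}. With many commodities, all of these bounds are at least quadratic.

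In undirected graphs, a coarser answer can be found much faster. Cut-based methods take almost-linear time and lose a polylogarithmic factor \cite{RST14}. Haeupler, Hershkowitz, Li, Roeyskoe and Saranurak \cite{HHLRS24} brought the loss down to a constant: using low-step flow emulators, they obtain a $2^{\poly(1/\epsilon)}$-approximation in $(m+k)^{1+\epsilon}$ time. Haeupler, Long and Saranurak \cite{HLS24} reach the same trade-off for non-concurrent flow with unit vertex capacities. To our knowledge these bounds have not been improved. Both rest on recursive constructions in which every layer multiplies the length of the flow paths.

Far better trade-offs are known for distances. The oracles of Thorup and Zwick \cite{TZ05} approximate distances within $2r-1$ after $O(rmn^{1/r})$ preprocessing time. Flows with costs contain distance problems as the special case of large capacities, so this is a natural target for flows as well.

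\subsection{Our Results}

We show that the value of a multi-commodity flow can be approximated with the Thorup--Zwick trade-off.

\begin{theorem}[Concurrent/Non-Concurrent Flow (informal)]\label{thm:informal}
For every integer $r\ge1$ and constant $\delta>0$, a randomized algorithm approximates the concurrent and the non-concurrent flow value of an undirected graph within $2r-1+\delta$ in $\Otil(m^{1+o(1)}n^{1/r}+k)$ time.
\end{theorem}

For example, a factor $3+\delta$ takes $m^{1+o(1)}\sqrt n+\Otil(k)$ time. For constant $\epsilon\in(0,1]$, the choice $r=\lfloor1/\epsilon\rfloor+1$ gives a $(2/\epsilon+2)$-approximation in $O((m+k)^{1+\epsilon})$ time, an exponential improvement on the factor in \cite[Theorem~1.1]{HHLRS24}. The formal statement is Theorem~\ref{thm:main}. We also prove the following.
\begin{itemize}
\item \textbf{Costs and Vertex Capacities:} Vertices and edges may have arbitrary polynomially bounded capacities and costs, and the flow may be subject to a budget.
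\item \textbf{Implicit Flows:} The reported value is attained by a feasible flow $F$. In the same time bound we can draw a random flow $\tilde F$ with $\E[\tilde F]=F$, and report the edge flow of any subset of the commodities of $\tilde F$.
\item \textbf{Optimality Among Aggregations:} The algorithm bounds the optimum by merging the pairs into $\Otil(n^{1/r})$ commodities. Under the girth conjecture, merging them into $o(n^{1/r})$ commodities can lose a factor $2r+1-o(1)$ (Theorem~\ref{thm:lower}).
\end{itemize}

Two features of \cite{HHLRS24} are not retained. Their algorithm is parallel, while ours is sequential. Their flow oracle answers queries about one feasible flow, while our sample $\tilde F$ is feasible only in expectation. Also, our lower bound concerns a method and not all algorithms. For distances between $O(n)$ given pairs, constants better than $2r-1$ are known \cite{KRV26}.

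\subsection{Our Techniques}

We use no expanders, emulators or dynamic distance oracles. Let $K\approx n^{1/r}$.

\paragraph*{Step 1: Aggregating Commodities.}
Color the pairs with $q$ colors, and allow a source to deliver to any sink of its color. This relaxation has $q$ commodities and can be solved with $\Otil(q)$ minimum-cost flows \cite{Rad97,GK96}. Applying Matou\v{s}ek's embedding into $\ell_\infty^{\Otil(K)}$ \cite{Mat96} to the optimal dual metric, in the manner of \cite{LLR95}, shows that some relaxation with $\Otil(K)$ colors loses only $2r-1$. That metric, however, is what we are trying to compute. We instead derive each coloring from the solutions of earlier relaxations, which is reminiscent of the cut-matching game \cite{KRV09}.

\paragraph*{Step 2: Serving and Spreading.}
Every source is a \emph{hub} and starts with two units of mass per unit of demand. Mass moves between terminals and remembers its hub and its route. Once mass of one hub is present at both ends of a pair, the two routes join to \emph{serve} that pair.

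To move the mass, we color the hubs at random with slightly more than $K$ colors and solve the relaxation. Mass that reaches a sink of its own hub serves a pair. The remaining mass reaches sinks of other hubs, and two given hubs rarely share a color. Averaged over all colorings, this remaining flow is therefore spread so thinly that a random $1/K$ fraction of the hubs reaches every pair in the right proportion. We never compute the average. It only shows that a certain $K$-commodity instance is feasible, and we solve that instance directly.

\paragraph*{Step 3: Following One Branch.}
The hubs now form $K$ classes. Scaled by $K$, each class is a problem of the same kind with about $K$ times fewer hubs. This mirrors the sampling hierarchy of \cite{TZ05}, but committing to one class would overload the edges near its hubs, and recursing on all classes would be too slow. As in Knuth's estimator for search trees \cite{Knu75}, we follow one random class and analyze the expectation. In expectation, each of the first $r-1$ levels adds congestion $2$, and the last adds $1$. The losses add up because routes are only concatenated.

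\section{Overview}

Section~\ref{sec:prelim} states the few-commodity solver, which is derived in Appendix~\ref{sec:transport}. Section~\ref{sec:spread} implements one level of serving and spreading. Section~\ref{sec:test} chains $r$ levels into a test that either refutes a demand or shows that it is routable with congestion about $2r-1$. Section~\ref{sec:main} applies the test to both flow problems, and Section~\ref{sec:lower} proves the lower bound.

\section{Preliminaries}\label{sec:prelim}

Let $G=(V,E)$ be a connected undirected graph, and call the members of $X=V\cup E$ \emph{elements}. Each element $y$ has a capacity $u(y)$ and a cost $b(y)$, and there is a budget $B$. An instance with edge capacities only is obtained by giving each vertex the total capacity of its edges. The pairs $(s_i,t_i)_{i\in[k]}$ are distinct and have $s_i\ne t_i$. Let $\sigma\le\min\{n,k\}$ be the number of distinct sources. For a nonnegative vector, $|\cdot|$ is the sum of its entries.

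\begin{assumption}
The input capacities, demands and budget are integers in $[1,N]$, and the costs are integers in $[0,N]$, where $m\le N=\poly(m)$.
\end{assumption}

Fix $r\ge1$ and $\delta\in(0,1)$. We may assume $r\le1+\log_2n$, since for this value $n^{1/r}$ is already at most $2$. We use the following parameters, where $\gamma$, $K$ and $T$ are powers of two:
\[
\frac{\delta}{256r^2}<\gamma\le\frac{\delta}{128r^2},\qquad
\sigma^{1/r}\le K<2\sigma^{1/r},\qquad
T=\Theta\Bigl(\gamma^{-2}\log\frac N\gamma\Bigr),\qquad J=KT.
\]
The constant in $T$ is sufficiently large. The notation $\Otil$ hides $\poly(\log N,1/\gamma)$, and running times are expected. Internally we allow dyadic rationals with $\Otil(1)$ bits in place of integers. Each level of our algorithm lengthens the flow amounts by $O(\log(N/\gamma))$ bits, so they are stored exactly.

\paragraph{Flows and Congestion.}
A \emph{flow} $F$ assigns nonnegative values to finitely many walks. A single vertex counts as a walk. The \emph{load} $\ld(F)\in\R^X$ is the total value passing through each element, counted with multiplicity and including endpoints. Shortening walks to paths does not increase it.

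The \emph{resources} are $R=X\cup\{\$\}$. For a load $f$, put
\[
\|f\|_y=f(y)/u(y),\qquad \|f\|_\$=\ip bf/B,\qquad \|f\|=\max_{\rho\in R}\|f\|_\rho .
\]
The \emph{congestion} of $F$ is $\|\ld(F)\|$, and $F$ is \emph{feasible} if this is at most $1$. The flow \emph{routes} the demand $x\in\R^k$ if it is a sum of flows on $(s_i,t_i)$-walks of value $x_i$. A demand is \emph{routable} if a feasible flow routes it.

\paragraph{Prices and Refutations.}
Prices $p\in\R^R$ define lengths $\ell_p(y)=p_y/u(y)+p_\$\,b(y)/B$. Let $\dist_p(v,v')$ be the least total length of the elements on a $(v,v')$-walk. For every load $f$,
\begin{equation}\label{eq:weak}
\ip{\ell_p}f=\sum_{\rho\in R}p_\rho\|f\|_\rho\le|p|\cdot\|f\|.
\end{equation}

\begin{definition}[Refutation]
A \emph{refutation} of a demand $x$ is a pair $(p,h)$ with $|p|=1$, $0\le h_i\le\dist_p(s_i,t_i)$ for all $i$, and $\ip xh\ge1+\gamma$.
\end{definition}

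By \eqref{eq:weak}, every routable $x^*$ satisfies $\ip{x^*}h\le1$. In particular, a routable demand has no refutation.

\subsection{Few-Commodity Transport}

A \emph{task} is a pair $(\alpha,\beta)$ of vectors in $\R^V$. A flow \emph{performs} it if at most $\alpha(v)$ starts and exactly $\beta(v)$ ends at each vertex $v$. The task is \emph{balanced} if $|\alpha|=|\beta|$. The next lemma is a variant of the round-robin method of \cite{Rad97,GK96}.

\begin{lemma}[Transport]\label{lem:transport}
Given tasks $(\alpha_c,\beta_c)_{c\in[q]}$, a bound $\theta\in[1,3]$ and a load $f_0$ with $\|f_0\|\le\theta$, the algorithm \textsc{Transport} runs in $\Otil(qm^{1+o(1)})$ time. It either fails or returns flows $F_c$ performing the tasks with $\|f_0+\sum_c\ld(F_c)\|\le(1+8\gamma)\theta$. Moreover:
\begin{enumerate}
\item It does not fail if some flows perform the tasks with $\|f_0+\sum_c\ld(F_c)\|\le\theta$.
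\item If it fails while $f_0=0$ and all tasks are balanced, it returns prices $p$ with $|p|=1$ and functions $\phi_c,\psi_c$ on $V$ such that $\psi_c(v')-\phi_c(v)\le\dist_p(v,v')$ for all $c,v,v'$, and
\[
\sum_c\bigl(\ip{\beta_c}{\psi_c}-\ip{\alpha_c}{\phi_c}\bigr)\ge(1+\gamma)\theta.
\]
\item Each $F_c$ consists of $\Otil(m)$ \emph{pieces}. A piece is a path with a value, and only its endpoints and value are listed. In $\Otil(m)$ time we can compute the load and the directed edge flow of any linear combination of these paths, or find those that visit a given vertex.
\end{enumerate}
\end{lemma}

We freely cut a piece into several pieces with the same path and the same total value.

\subsection{Hubs, Tokens and Color Flows}

An \emph{orientation} names one terminal of each pair its \emph{near end} $a_i$ and the other its \emph{far end} $z_i$. Given a set of vertices called \emph{hubs}, a \emph{placement} $\mu$ assigns a mass $\mu_g(i)\ge0$ to each hub $g$ and pair $i$. An index $(g,i)$ of positive mass is a \emph{token}, and we think of it as sitting at $a_i$. Write $\mu(i)=\sum_g\mu_g(i)$.

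\begin{lemma}[Color Flow]\label{lem:color}
Let $\theta\in\{1,2\}$, let $\mu$ be a placement with $\mu(i)\le\theta x_i$ for all $i$, and let $\chi$ color the hubs with $J$ colors. In $\Otil(Km^{1+o(1)}+k+|\supp\mu|)$ time, $\textsc{ColorFlow}(\mu,\chi,\theta)$ returns either a refutation of $x$ or a flow of congestion at most $(1+8\gamma)\theta$ with the following properties.
\begin{enumerate}
\item Every piece has an \emph{origin} token $(g,i)$ and a \emph{target} token $(g',i')$ with $\chi(g)=\chi(g')$, and it runs from $a_i$ to $z_{i'}$.
\item Every token $(g,i)$ is the origin of total value exactly $\mu_g(i)$ and the target of total value exactly $\mu_g(i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Create one balanced task per color, in which each token $(g,i)$ of that color supplies $\mu_g(i)$ at $a_i$ and demands $\mu_g(i)$ at $z_i$. Call \textsc{Transport} with $f_0=0$.

Suppose it succeeds. For a fixed color and vertex $v$, the pieces starting at $v$ have the same total value as the tokens sitting at $v$. Lay both out along an interval and cut the pieces at the token boundaries. This assigns origins and adds at most one piece per token. Targets are assigned in the same way.

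Suppose it fails. Let $h_i$ be the maximum of $0$ and of $\psi_{\chi(g)}(z_i)-\phi_{\chi(g)}(a_i)$ over the tokens $(g,i)$. Then $h_i\le\dist_p(s_i,t_i)$ because $G$ is undirected, and
$\theta\ip xh\ge\sum_{g,i}\mu_g(i)h_i\ge(1+\gamma)\theta$.
\end{proof}

\section{Serving and Spreading}\label{sec:spread}

This section implements one level of the recursion. A piece is \emph{labelled} $(g,i,i')$ if it carries mass of the token $(g,i)$ from $a_i$ to $z_{i'}$. A dot in a label stands for any entry.

\begin{definition}[Transition]\label{def:transition}
A \emph{transition} for a placement $\mu$ consists of a partition of the hubs into classes $\mathcal C_1,\dots,\mathcal C_K$, a vector $\mu'\in\R^k$, and flows $\Fin,F_1,\dots,F_K$ with labelled pieces. The labels of $F_c$ use only hubs in $\mathcal C_c$. Let $S(i)$ be the value of the pieces of $\Fin$ labelled $(\cdot,\cdot,i)$. We require:
\begin{enumerate}
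\item \textup{Mass:} For all $g,i$, the value of all pieces labelled $(g,i,\cdot)$, plus the value of the pieces of $\Fin$ labelled $(g,\cdot,i)$, is at most $\mu_g(i)$.
\item \textup{Even spread:} For all $c,i$, the pieces of $F_c$ labelled $(\cdot,\cdot,i)$ have value $\mu'(i)/K$.
\item \textup{Balance:} For all $i$, $\mu'(i)\le\mu(i)$ and $2S(i)+\mu'(i)\ge(1-5\gamma)\mu(i)$.
\item \textup{Congestion:} $\Fin+\sum_cF_c$ has congestion at most $2(1+18\gamma)$.
\end{enumerate}
\end{definition}

The flow $\Fin$ will serve $S(i)$ units of pair $i$. Each of its pieces uses mass twice, once to travel and once to wait at the near end of the pair being served.

\begin{theorem}[Serve or Spread]\label{thm:spread}
Given a demand $x$, an orientation, and a placement with $\mu(i)\le2x_i$ for all $i$, Algorithm~\ref{alg:spread} returns a refutation of $x$, returns a transition for $\mu$, or aborts. It aborts with probability at most $\gamma/(4r)$. It takes $\Otil(Km^{1+o(1)}+k+|\supp\mu|)$ time, which includes labelling $\Fin$ and any one requested $F_c$. The labelled $F_c$ has at most $|\supp\mu|+k+\Otil(m)$ pieces.
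\end{theorem}

\subsection{Construction and Analysis}

\begin{algorithm}[ht]
\caption{$\textsc{ServeOrSpread}(\mu)$}\label{alg:spread}
\begin{enumerate}
\item Initialize the \emph{waiting mass} $w\gets\mu$. For $\tau=1,\dots,T$:
\begin{enumerate}
\item Call a token $(g,i)$ \emph{active} if $w_g(i)\ge3\gamma\mu_g(i)$. Let $\mu^\tau$ be $\mu$ restricted to the active tokens.
\item Color the hubs independently and uniformly with $J$ colors, obtaining $\chi_\tau$. Call $\textsc{ColorFlow}(\mu^\tau,\chi_\tau,2)$. If it gives a refutation, return it.
\item Let $\Fin_\tau$ consist of the pieces whose origin and target have the same hub, and let $\Fex_\tau$ consist of the others.
\item For each active $(g,i)$, decrease $w_g(i)$ by $\frac1T\bigl(\mu_g(i)+\text{value of $\Fin_\tau$ with target }(g,i)\bigr)$.
\end{enumerate}
\item Let $\Fin=\frac1T\sum_\tau\Fin_\tau$ and $\Fex=\frac1T\sum_\tau\Fex_\tau$. Let $\out_g(i)$ be the value of $\Fex$ with origin $(g,i)$, and $\inn(i)$ its value with target $(\cdot,i)$. Set $\mu'(i)=\max\{0,\inn(i)-2\gamma\mu(i)\}$.
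\item Put each hub into one of $\mathcal C_1,\dots,\mathcal C_K$ independently and uniformly. In task $c$, each token $(g,i)$ with $g\in\mathcal C_c$ supplies $\out_g(i)+w_g(i)$ at $a_i$, and each pair $i$ demands $\mu'(i)/K$ at $z_i$.
\item Call \textsc{Transport} on these $K$ tasks with $f_0=\ld(\Fin)$ and $\theta=2(1+8\gamma)(1+\gamma)$. If it fails, abort. Otherwise return the classes, $\mu'$, $\Fin$ and the resulting flows $F_1,\dots,F_K$.
\end{enumerate}
\end{algorithm}

We begin with the mass accounting.

\begin{lemma}\label{lem:account}
If Step 1 finishes without a refutation, then $\gamma\mu_g(i)\le w_g(i)<3\gamma\mu_g(i)$ for every token, and $\mu(i)=2S(i)+\inn(i)+\sum_gw_g(i)$ for every pair.
\end{lemma}

\begin{proof}
In each round, an active token loses between $\mu_g(i)/T$ and $2\mu_g(i)/T\le2\gamma\mu_g(i)$. Hence $w_g(i)$ never drops below $\gamma\mu_g(i)$. A token that ended with $w_g(i)\ge3\gamma\mu_g(i)$ would have been active in all $T$ rounds and lost all its mass, which is impossible.

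Let $Q(i)=\frac1T\sum_\tau\mu^\tau(i)$. Summing Step 1(d) over rounds and hubs gives $\mu(i)=\sum_gw_g(i)+Q(i)+S(i)$. In round $\tau$, the tokens of pair $i$ are the target of value exactly $\mu^\tau(i)$, so $Q(i)=S(i)+\inn(i)$.
\end{proof}

The main point is that the tasks of Step 3 can be performed in the capacity that $\Fin$ leaves free. We defer the proof to Section~\ref{sec:feasible}.

\begin{lemma}[Feasibility of Spreading]\label{lem:feasible}
Algorithm~\ref{alg:spread} aborts with probability at most $\gamma/(4r)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:spread}]
A piece of $\Fin$ with origin $(g,i)$ and target $(g,i')$ is labelled $(g,i,i')$. We label $F_c$ by cutting its pieces as in Lemma~\ref{lem:color}, so that each token sends at most its supply and each pair receives its demand. This adds at most $|\supp\mu|+k$ pieces and gives Property 2.

By Step 1(d), $\mu_g(i)$ is the sum of $\out_g(i)+w_g(i)$, the value of $\Fin$ with origin $(g,i)$, and the value of $\Fin$ with target $(g,i)$. This gives Property 1. Property 3 follows from Lemma~\ref{lem:account}, because $\inn(i)-2\gamma\mu(i)\le\mu'(i)\le\inn(i)$. Property 4 holds since $2(1+8\gamma)^2(1+\gamma)\le2(1+18\gamma)$ for $\gamma\le1/128$.

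The algorithm makes $T$ calls to \textsc{ColorFlow} and one further call to \textsc{Transport}. The load of $\Fin$ is computed by Lemma~\ref{lem:transport}(3). The $K$ tasks of Step 3 share one demand vector, which is built once. This gives the running time.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:feasible}: Feasibility of Spreading}\label{sec:feasible}

\paragraph{The averaged flow.}
Regard $\Fex_\tau$ as a nonnegative function on triples (origin, target, path). Set it to zero if a refutation is found in round $\tau$ or earlier. Define
\[
\bar F=\frac1T\sum_{\tau=1}^T\E\bigl[\Fex_\tau\bigm|\text{history before round }\tau\bigr].
\]
This flow is used only in the analysis.

\paragraph{$\bar F$ is close to $\Fex$.}
Let $\Psi$ be a linear function of flows such that always $0\le\Psi(\Fex_\tau)\le M$. By Azuma's inequality, $|\Psi(\bar F)-\Psi(\Fex)|\le\gamma M$ except with probability $2e^{-\gamma^2T/2}$. We apply this to the value with origin $(g,i)$, where $M=\mu_g(i)$; to the value with target $(\cdot,i)$, where $M=\mu(i)$; and to $\|\ld(\cdot)\|_\rho$, where $M=2(1+8\gamma)$.

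Suppose that none of these exceptions occurs and that Step 1 finishes. Using Lemma~\ref{lem:account} in (a), we obtain:
\begin{enumerate}
\item[(a)] The value of $\bar F$ with origin $(g,i)$ is at most $\out_g(i)+\gamma\mu_g(i)\le\out_g(i)+w_g(i)$.
\item[(b)] The value of $\bar F$ with target $(\cdot,i)$ is at least $\inn(i)-\gamma\mu(i)$.
\item[(c)] $\|\ld(\Fin)+\ld(\bar F)\|\le\|\ld(\Fin+\Fex)\|+2\gamma(1+8\gamma)\le2(1+8\gamma)(1+\gamma)$.
\end{enumerate}

\paragraph{$\bar F$ is thinly spread.}
Let $\bar F(g\to i)$ be the value of $\bar F$ with origin $(g,\cdot)$ and target $(\cdot,i)$. In round $\tau$, such a piece of $\Fex_\tau$ has a target $(g',i)$ with $g'\ne g$ and $\chi_\tau(g')=\chi_\tau(g)$. That target receives at most $\mu_{g'}(i)$. Since $\chi_\tau$ is independent of the history,
\begin{equation}\label{eq:thin}
\bar F(g\to i)\le\sum_{g'\ne g}\frac{\mu_{g'}(i)}J\le\frac{\mu(i)}J,
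\qquad\text{and also}\qquad
\sum_g\bar F(g\to i)\le\mu(i).
\end{equation}

\paragraph{Every class reaches every pair.}
Condition on Step 1, which determines $\bar F$. Fix $c$ and $i$ with $\mu(i)>0$, and let $Z_g=\bar F(g\to i)\cdot\mathbf 1[g\in\mathcal C_c]$. These variables are independent and nonnegative. By \eqref{eq:thin}, $\sum_g\E[Z_g^2]\le\mu(i)^2/(JK)$. By (b), $\E[\sum_gZ_g]\ge(\inn(i)-\gamma\mu(i))/K$.

A sum of independent nonnegative variables falls $\xi$ below its mean with probability at most $\exp(-\xi^2/(2\sum_g\E[Z_g^2]))$. Taking $\xi=\gamma\mu(i)/K$, we get
\begin{equation}\label{eq:reach}
\sum_{g\in\mathcal C_c}\bar F(g\to i)\ge\mu'(i)/K
\end{equation}
except with probability $e^{-\gamma^2J/(2K)}=e^{-\gamma^2T/2}$.

\paragraph{Conclusion.}
There are $\poly(N)$ exceptional events, so by the choice of $T$ their union has probability at most $\gamma/(4r)$. Suppose none occurs. Take the part of $\bar F$ whose origins have hubs in $\mathcal C_c$. For each pair $i$, scale the portion with target $(\cdot,i)$ down to value $\mu'(i)/K$, which \eqref{eq:reach} allows. By (a), the result performs task $c$. The $K$ resulting flows together have load at most $\ld(\bar F)$. By (c) and Lemma~\ref{lem:transport}(1), Step 4 does not fail.\qed

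\section{Testing Routability}\label{sec:test}

We now chain $r$ levels together. Let $\Lambda=(2r-1)(1+20\gamma)$.

\begin{theorem}[Routability Test]\label{thm:test}
Given a demand $x$, the algorithm \textsc{Test} runs in $\Otil(Km^{1+o(1)}+k)$ time and either returns a refutation of $x$ or accepts. There is a set of \emph{good} demands with the following properties.
\begin{enumerate}
\item A demand that is not good is accepted with probability at most $(\gamma/N)^C$, for any desired constant $C$.
\item If $x$ is good, some flow $F$ routes $(1-5r\gamma)x$ with congestion at most $\Lambda$. In the same time bound we can draw a random flow $\tilde F$ that routes this demand and has $\E[\tilde F]=F$. It is a list of $\Otil(Km+k)$ walks, each a concatenation of at most $2r-1$ pieces.
\end{enumerate}
\end{theorem}

\subsection{Construction and Analysis}

\textsc{Test} performs $O(\gamma^{-1}\log(N/\gamma))$ independent runs of Algorithm~\ref{alg:run}. If some run finds a refutation, \textsc{Test} returns it, and otherwise it accepts. We call $x$ \emph{good} if a run completes with probability at least $1-\gamma$.

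\begin{algorithm}[ht]
\caption{$\textsc{Run}(x)$}\label{alg:run}
\begin{enumerate}
\item Let the hubs be the sources. For each $i$, set $(a_i,z_i)=(s_i,t_i)$ and create a token $(s_i,i)$ of mass $2x_i$. Call this placement $\mu$.
\item For each level $j=1,\dots,r-1$:
\begin{enumerate}
\item Call $\textsc{ServeOrSpread}(\mu)$. If it refutes $x$ or aborts, do the same.
\item Choose $c\in[K]$ uniformly and keep only the hubs in $\mathcal C_c$.
\item Let the new $\mu_g(i)$ be $K$ times the value of the pieces of $F_c$ labelled $(g,\cdot,i)$. Swap $a_i$ and $z_i$ for all $i$.
\end{enumerate}
\item (Level $r$.) If more than $J$ hubs remain, abort. Otherwise let $\chi$ give them distinct colors and call $\textsc{ColorFlow}(\mu/2,\chi,1)$. If it gives a refutation, return it. If not, the run \emph{completes}.
\end{enumerate}
\end{algorithm}

By even spread, the placement created in Step 2(c) has total mass exactly $\mu'(i)$ at pair $i$, whichever class is chosen. By balance, the invariant $\mu(i)\le2x_i$ is maintained, so all calls are valid.

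At level $r$, the origin and target of each piece have the same hub. We denote the flow of this level by $\Fin$ as well. It satisfies the mass property of Definition~\ref{def:transition}, has $S(i)=\mu(i)/2$, and has congestion at most $1+8\gamma$.

\begin{lemma}\label{lem:run}
A run takes $\Otil(Km^{1+o(1)}+k)$ time and aborts with probability at most $\gamma/2$.
\end{lemma}

\begin{proof}
Each level adds at most $k+\Otil(m)$ tokens, so there are always $\Otil(m+k)$ of them. The time bound follows from Theorem~\ref{thm:spread} and Lemma~\ref{lem:color}.

Step 2 aborts with probability at most $\gamma/4$ in total. Each hub survives Step 2(b) with probability $1/K$, so the expected number of hubs reaching Step 3 is at most $\sigma/K^{r-1}\le K$. By Markov's inequality, Step 3 aborts with probability at most $K/J=1/T\le\gamma/4$.
\end{proof}

The next lemma is proved in Section~\ref{sec:expected}.

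\begin{lemma}[Expected Load]\label{lem:expected}
Within the time bound of a run, a completed run can be turned into a flow $\tilde F$ that routes $(1-5r\gamma)x$ and has the form described in Theorem~\ref{thm:test}. Moreover,
\[
\bigl\|\E[\ld(\tilde F)\cdot\mathbf 1[\text{the run completes}]]\bigr\|\le(2r-1)(1+18\gamma).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:test}]
If $x$ is not good, then by Lemma~\ref{lem:run} each run finds a refutation with probability more than $\gamma/2$. This gives the first claim.

If $x$ is good, let $F=\E[\tilde F\mid\text{the run completes}]$. This flow routes $(1-5r\gamma)x$. By Lemma~\ref{lem:expected}, its congestion is at most $(2r-1)(1+18\gamma)/(1-\gamma)\le\Lambda$. To draw $\tilde F$, repeat the run until it completes.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:expected}: Expected Load}\label{sec:expected}

\paragraph{Trails.}
At the start of level $j$, each token $(g,i)$ holds a list of \emph{trails}, with values summing to $\mu_g(i)$. A trail is a sequence of $j-1$ paths whose concatenation leads from $g$ to $a_i$. At level $1$ we have $a_i=g$ and the sequence is empty. The load of a trail is its value times the sum of the loads of its paths. To \emph{withdraw} $\xi$ from a token means to remove trails of total value $\xi$ from its list, splitting at most one.

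\paragraph{Construct $\tilde F$.}
At each level we process the pieces of $\Fin$ first and then, if $j<r$, those of the chosen $F_c$. Consider a piece with path $P$, value $\xi$ and label $(g,i,i')$.
\begin{itemize}
\item If it belongs to $\Fin$, withdraw $\xi$ from $(g,i')$ and $\xi$ from $(g,i)$, and match the two sets of trails by value. Follow a trail of $(g,i')$ backwards from $a_{i'}$ to $g$, then the matched trail of $(g,i)$ from $g$ to $a_i$, and then $P$ to $z_{i'}$. This delivers $\xi$ units between the terminals of pair $i'$, along walks made of $2j-1$ pieces.
\item If it belongs to $F_c$, withdraw $\xi$ from $(g,i)$. Append $P$ to these trails, multiply their values by $K$, and give them to the new token $(g,i')$.
\end{itemize}
The mass property guarantees that all withdrawals are possible. Each withdrawal splits at most one trail, so the total number of trails and walks is $\Otil(Km+k)$.

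\paragraph{Amount delivered.}
Let $\mu^{(j)}(i)$ and $S^{(j)}(i)$ be the values of $\mu(i)$ and $S(i)$ at level $j$, and put $\mu^{(r+1)}=0$. In a completed run,
\[
2S^{(j)}(i)+\mu^{(j+1)}(i)\ge\mu^{(j)}(i)-10\gamma x_i\qquad(1\le j\le r).
\]
Summing and using $\mu^{(1)}(i)=2x_i$ shows that pair $i$ receives $\sum_jS^{(j)}(i)\ge(1-5r\gamma)x_i$. We discard any excess and orient each walk from $s_i$ to $t_i$. This is $\tilde F$.

\paragraph{Load.}
Let $H_j$ be the total load of all trails at the start of level $j$, so $H_1=0$, and put $H_{r+1}=0$. Let $Y_j$ be the load of the walks delivered at level $j$. Let $L_j$ be the load of $\Fin+\sum_cF_c$ at level $j$, summed over \emph{all} classes; at level $r$ it is the load of $\Fin$. If the run stops without completing level $j$, set $Y_{j'}=L_{j'}=H_{j'+1}=0$ for all $j'\ge j$.

Condition on everything up to the choice of the class at level $j$. Each class is chosen with probability $1/K$ and then scaled by $K$. So $\E[H_{j+1}]$ is the unscaled load of the trails that all the flows $F_c$ would withdraw, plus $\sum_c\ld(F_c)$. Different classes withdraw from different tokens, and none of them uses a trail withdrawn for $\Fin$. The load of a concatenation is at most the sum of the loads of its paths. Therefore, coordinatewise,
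\[
Y_j+\E[H_{j+1}]\le H_j+L_j .
\]
This also holds at level $r$ and for stopped runs. Taking expectations and summing over $j$ gives $\E[\sum_jY_j]\le\E[\sum_jL_j]$.

In every run, $\|L_j\|\le2(1+18\gamma)$ for $j<r$ and $\|L_r\|\le1+8\gamma$. In a completed run, $\ld(\tilde F)\le\sum_jY_j$. The lemma follows because $\|\cdot\|$ is monotone and convex.\qed

\section{$(2r-1)$-Approximate Concurrent/Non-Concurrent Flow}\label{sec:main}

We can now state and prove the formal version of Theorem~\ref{thm:informal}. Recall that feasibility includes the budget.

\begin{definition}[Flow Problems]
Given a demand $D\in[1,N]^k$, the \emph{concurrent flow value} is the largest $\lambda$ such that $\lambda D$ is routable. The \emph{non-concurrent flow value} is the largest $|x|$ over routable demands $x$.
\end{definition}

\begin{theorem}[Concurrent/Non-Concurrent Flow]\label{thm:main}
Let $r\ge1$ be an integer and $\delta\in(0,1)$. For either problem, with optimum $\lambda^*$, a randomized algorithm running in time
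\[
\bigl(m^{1+o(1)}\sigma^{1/r}+k\bigr)\cdot\poly(\log m,1/\delta)
\]
returns a number $\hat\lambda$ that always satisfies $\hat\lambda\ge\lambda^*/(2r-1+\delta)$. With high probability, there is a feasible solution $F$ of value at least $\hat\lambda$, so that $\hat\lambda\le\lambda^*$. In this event, the same time suffices to draw a flow $\tilde F$ with $\E[\tilde F]=F$, and to compute the directed edge flow of any given subset of the commodities of $\tilde F$.
\end{theorem}

\begin{proof}
In both problems, $\lambda^*$ lies between $1/\poly(N)$ and $\poly(N)$. We try $\Otil(1)$ dyadic guesses $\lambda$ that cover this range with consecutive ratios at most $1+\gamma$. Below we give a procedure that makes $\Otil(1)$ calls to \textsc{Test} and has two properties:
\begin{enumerate}
\item[(i)] It accepts every $\lambda\le\lambda^*$.
\item[(ii)] If it accepts $\lambda$ and every demand accepted by \textsc{Test} is good, then there is a feasible solution of value at least $(1-9r\gamma)\lambda/\Lambda$.
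\end{enumerate}
We return $\hat\lambda=(1-9r\gamma)\lambda/\Lambda$ for the largest accepted guess. By a union bound, all accepted demands are good with high probability. By (i),
\[
\frac{\lambda^*}{\hat\lambda}\le\frac{(1+\gamma)\Lambda}{1-9r\gamma}\le(2r-1)(1+35r\gamma)\le2r-1+\delta .
\]

\paragraph{Concurrent flow.}
Call $\textsc{Test}(\lambda D)$. A routable demand has no refutation, which gives (i). Scaling the flow of Theorem~\ref{thm:test} by $1/\Lambda$ gives (ii).

\paragraph{Non-concurrent flow.}
Here we must also search for the demand, and we let the refutations guide the search. First scale all capacities and $B$ by a polynomially bounded multiple of $1/\gamma$, so that only guesses $\lambda\ge1/\gamma$ are needed.

For a guess $\lambda$, build a graph $G^+$ as follows. Attach a new leaf $v'$ to each vertex $v$, and join all these leaves to one new vertex $o$. All new elements have cost $0$. The vertex $o$ has capacity $\gamma\lambda$, and the other new elements have capacity $\lambda$. The pairs become $(s'_i,t'_i)$. Because of the path through $o$, every refutation $(p,h)$ in $G^+$ has
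\[
0\le h_i\le\dist_p(s_i',t_i')\le\frac1{\gamma\lambda}.
\]

We run the multiplicative weights algorithm on the $k$ pairs with rate $\gamma/2$, for $M=\lfloor4\gamma^{-3}\ln k\rfloor+1$ rounds. In a round with distribution $\pi$, round $\lambda\pi$ down to a dyadic demand $x$ with $|x|\ge(1-\gamma)\lambda$, and call $\textsc{Test}(x)$ in $G^+$. If \textsc{Test} accepts, we accept $\lambda$. Otherwise we use the loss vector $\gamma\lambda h\in[0,1]^k$. If no round accepts, we reject.

For (i), let $\lambda\le\lambda^*$. Some demand $x^*$ with $|x^*|=\lambda$ is routable in $G$, and hence in $G^+$. Suppose that every round yields a refutation. In each round the loss of $\pi$ is at least $\gamma\ip xh\ge\gamma(1+\gamma)$, while the loss of the distribution $x^*/\lambda$ is $\gamma\ip{x^*}h\le\gamma$. For losses in $[0,1]$ and rate $\eta\le1/2$, the algorithm's total loss is at most $1+\eta$ times that of any fixed distribution, plus $(\ln k)/\eta$ \cite[Theorem~2.1]{AHK12}. Thus
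\[
M\gamma(1+\gamma)\le(1+\gamma/2)M\gamma+(2\ln k)/\gamma,
\]
which contradicts the choice of $M$.

For (ii), let $x$ be the accepted demand. Theorem~\ref{thm:test} gives a flow in $G^+$ of value at least $(1-5r\gamma)(1-\gamma)\lambda$ and congestion at most $\Lambda\le3r$. At most $\Lambda\gamma\lambda$ of it passes through $o$. Delete those walks and erase the leaves from the others. What remains is a flow between the original pairs in $G$ of value at least $(1-9r\gamma)\lambda$. Scale it by $1/\Lambda$.

\paragraph{The implicit flow.}
The scaling, deletion and erasure above are linear in the flow, so applying them to the sample of Theorem~\ref{thm:test} gives $\E[\tilde F]=F$. The walks through $o$ are recognized by Lemma~\ref{lem:transport}(3). To answer a query, add up, for each piece and each direction, the values of the walks of the queried commodities that use it. Then evaluate these combinations by Lemma~\ref{lem:transport}(3).
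\end{proof}

\section{Optimality Among Aggregations}\label{sec:lower}

A \emph{$q$-aggregation} of a demand $x$ distributes at most $x_i$ units of each pair $i$ among $q$ colors and the two directions. Each unit supplies at one terminal and demands at the other, so each color becomes a balanced task. The \emph{congestion} of the aggregation is the least congestion with which these tasks can be performed together. It is a lower bound on the congestion needed to route $x$.

Every refutation found by \textsc{Test} comes from a $J$-aggregation of congestion more than $1$. A demand that needs congestion more than $2r-1+\delta$ is not good, so a run finds such an aggregation with probability more than $\gamma/2$. The next theorem shows that significantly fewer colors do not suffice. Its proof adapts Matou\v{s}ek's counting argument for $\ell_\infty$ embeddings \cite{Mat96}.

\begin{theorem}[Aggregation Lower Bound]\label{thm:lower}
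Let $\Gamma$ be a graph with $n$ vertices, $M\ge1$ edges and girth at least $2r+2$, and let $q\ge1$. There is an instance with costs on $n+1$ vertices whose demand needs congestion at least $2r+1$, although all its $q$-aggregations have congestion at most $1+O(r\log(r+1)\cdot qn/M)$.
\end{theorem}

\begin{proof}
Consider tuples of $q$ functions $\phi_c:V(\Gamma)\to\{0,\dots,2r+2\}$. A tuple \emph{stretches} an edge $vv'$ of $\Gamma$ if $|\phi_c(v)-\phi_c(v')|\ge2$ for some $c$. Let $Z=qn\log_2(2r+3)+2$.

Put each edge of $\Gamma$ into a set $Q$ independently with probability $1/2$. There are $(2r+3)^{qn}$ tuples. By a union bound, with probability at least $3/4$, every tuple whose stretched edges all lie in $Q$ stretches fewer than $Z$ edges. Also $|Q|\ge M/2$ with probability at least $1/2$. Fix a set $Q$ with both properties.

Let $G$ consist of the edges of $\Gamma$ outside $Q$, each of cost $1$, together with a new vertex joined to all others by edges of cost $r+1$. Vertices have cost $0$. The pairs are the edges in $Q$, each with demand $1$. The budget and all capacities equal $k=|Q|$. By the girth assumption, every pair is at distance at least $2r+1$ with respect to the costs. Hence routing the demand needs congestion at least $2r+1$.

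Now take any $q$-aggregation and perform each task along paths at minimum cost. The total value is at most $k$, so the capacities are respected. By duality for transshipment, task $c$ costs $\ip{\beta_c-\alpha_c}{\phi_c}$ for some integer-valued $\phi_c$ that is $1$-Lipschitz with respect to the costs. All distances are at most $2r+2$, so we may shift $\phi_c$ into $\{0,\dots,2r+2\}$.

This tuple stretches no edge outside $Q$, so it stretches fewer than $Z$ edges. A stretched pair contributes at most $2r+2$ to the total cost, and any other pair at most $1$. The cost is therefore at most $k+(2r+1)Z$, and the congestion is at most $1+2(2r+1)Z/M$.
\end{proof}

The girth conjecture asserts that $M=\Omega(n^{1+1/r})$ is attainable, and it is known for $r=1,2,3,5$ (see \cite{TZ05}). For fixed $r$, it implies that $o(n^{1/r})$ colors can lose a factor $2r+1-o(1)$, whereas $\Otil(n^{1/r})$ colors lose at most $2r-1+\delta$. Unconditionally, the probabilistic deletion method gives $M=\Omega(n^{1+1/(2r)})$, so $n^\epsilon$ colors can lose a factor $\Omega(1/\epsilon)$.

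\appendix
\section{Derivation of Lemma~\ref{lem:transport}}\label{sec:transport}

The argument follows \cite{Rad97,GK96,GK07}. We include it because we need inequality supplies, the offset $f_0$, and the dual solution. It relies on the following result.

\begin{theorem}[\cite{CKL22}]\label{thm:mcf}
In a directed graph with $m$ arcs, integral demands and capacities bounded by $U$, and integral costs bounded by $C$, an exact minimum-cost flow can be computed in $m^{1+o(1)}\log U\log C$ time with high probability.
\end{theorem}

Optimal node potentials are then obtained from one shortest-path computation in the residual graph, which takes near-linear time \cite{BNW22}. They certify optimality, so we may repeat the computation until it is correct.

\paragraph{Algorithm.}
Scale $u$ and $B$ by $\theta$, so that we may assume $\theta=1$, and let $N$ be an integer bound on the new capacities. If some task has $|\alpha_c|<|\beta_c|$, fail at once. Treat $f_0$ as a task $0$ whose only solution has load $f_0$.

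We maintain nondecreasing weights $\omega\in\R^R$, initially all $1$, and write $W=|\omega|$. Obtain $\omega^-$ from $\omega$ by adding $\gamma W$ to the coordinate $\$$. Obtain $\omega^+$ from $\omega^-$ by adding $\gamma W/|X|$ to each element coordinate. Then $|\omega^+|=(1+2\gamma)W$.

Let $\eta=\gamma^2/2$, and let $\Pi$ be the least power of two that is at least $\ln|R|/(\eta\gamma)$. We make $\Pi$ passes. Each pass handles the tasks $c=0,\dots,q$ in turn, as follows.
\begin{enumerate}
\item Choose lengths $\ell$ with $\ell_{\omega^-}\le\ell\le\ell_{\omega^+}$ that are multiples of $\gamma W/(|X|N)$.
\item Among the flows performing task $c$, find one whose load $f$ minimizes
\[
\Phi(f)=\ip\ell f+2W\sum_{y\in X}\max\{0,f(y)-2u(y)\}.
\]
\item If the values of $\Phi$ found in this pass sum to more than $(1+4\gamma)W$, fail.
\item For each $\rho\in R$, put $\zeta=\eta\|f\|_\rho$ and multiply $\omega_\rho$ by a factor between $e^\zeta$ and $1+(1+\gamma)\zeta$.
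\end{enumerate}
For each task we return the average of its $\Pi$ flows. We show below that $\zeta\le\gamma$, so the interval in Step 4 is nonempty and leaves room to keep the weights at $\Otil(1)$ bits.

Step 2 is a minimum-cost flow problem. Split each element $y$ into $y^{\inn}$ and $y^{\out}$, joined by two arcs. One has capacity $2u(y)$ and cost $\ell(y)$. The other is uncapacitated and has cost $\ell(y)+2W$. Add a free arc from $y^{\out}$ to $\hat y^{\inn}$ whenever $y$ and $\hat y$ are incident. Supplies enter at the nodes $v^{\inn}$ and demands leave at the nodes $v^{\out}$. After scaling, all costs and capacities are integers with $\Otil(1)$ bits. Theorem~\ref{thm:mcf} therefore gives the running time.

\paragraph{Congestion.}
A flow that passes Step 3 has $\Phi(f)\le2W$. Hence $\|f\|_\$\le2/\gamma$ and $f(y)\le2u(y)+1\le3u(y)$, so $\zeta\le\gamma$. Step 4 increases $W$ by at most $(1+\gamma)\eta\ip{\ell_\omega}f\le(1+\gamma)\eta\Phi(f)$. Over one pass, this gives
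\[
W_{\mathrm{end}}-W_{\mathrm{start}}\le\eta(1+6\gamma)W_{\mathrm{end}},
\qquad\text{so}\qquad
\ln(W_{\mathrm{end}}/W_{\mathrm{start}})\le\eta(1+7\gamma).
\]
Let $\bar f$ be $f_0$ plus the load of the returned flows. At the end, $\exp(\eta\Pi\|\bar f\|_\rho)\le\omega_\rho\le|R|\exp(\eta\Pi(1+7\gamma))$ for every $\rho$. Thus $\|\bar f\|\le1+8\gamma$.

\paragraph{Property 1.}
Suppose that flows with loads $f_c^*$ perform the tasks and that $\|f_0+\sum_cf_c^*\|\le1$. They incur no penalty in $\Phi$. At any moment, all lengths used so far are at most the current $\ell_{\omega^+}$. By \eqref{eq:weak}, the sum in Step 3 is at most $\ip{\ell_{\omega^+}}{f_0+\sum_cf_c^*}\le(1+2\gamma)W$, so the algorithm does not fail.

\paragraph{Property 2.}
Consider the failing pass. Suppose task $c$ was solved in it with lengths $\ell_c$ and optimum $\Phi_c$. Let $\phi_c(v)$ and $\psi_c(v)$ be the optimal potentials of $v^{\inn}$ and $v^{\out}$. Let $\ell_c'(y)\ge0$ be the dual variable of the capacitated arc of $y$. By duality, $\psi_c(v')-\phi_c(v)$ is at most the $(\ell_c+\ell'_c)$-distance from $v$ to $v'$, and
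\[
\ip{\beta_c}{\psi_c}-\ip{\alpha_c}{\phi_c}=\Phi_c+2\ip u{\ell'_c}.
\]
For tasks not reached in this pass, take $\phi_c=\psi_c=\ell'_c=0$.

Obtain $p$ from the current $\omega^+$ by adding $u(y)\sum_c\ell'_c(y)$ to each element coordinate $y$. Then $\ell_p\ge\ell_c+\ell'_c$ for every solved task. With $A=\sum_c\ip u{\ell'_c}$, we have $|p|=(1+2\gamma)W+A$ and
\[
\sum_c\bigl(\ip{\beta_c}{\psi_c}-\ip{\alpha_c}{\phi_c}\bigr)>(1+4\gamma)W+2A\ge(1+\gamma)|p|.
\]
Divide $p$ and the potentials by $|p|$. To undo the initial scaling, multiply the potentials by $\theta$.

\paragraph{Property 3.}
Since $\ell>0$, each minimum-cost flow is acyclic. The blocking-flow procedure of \cite{ST83}, run with the flow values as capacities, decomposes it into $O(m)$ paths using $O(m)$ dynamic tree operations. Each path appears as a tree path, so its endpoints and value are found in $O(\log m)$ time. Replaying the same operations with a second counter on the arcs lets us add any coefficient along each path, or test whether it contains the arcs of a given vertex, in the same time. Each $F_c$ is an average of $\Pi=\Otil(1)$ such flows.\qed

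\end{document}
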